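# A $C^r$ connecting lemma for diffeomorphisms of the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the creation of homoclinic points for diffeomorphisms of $\mathbb S^2$ by means of transverse trajectories and Brouwer theory. The main tool is a forcing statement: a homoclinic orbit forces another one that visits every free disk at most once. We deduce that Hayashi's homoclinic connecting lemma for a periodic saddle holds on the sphere in the $C^r$ topology for every $r\le\infty$, with no conservativity, dissipation or genericity assumption. We also obtain a version for pseudo-orbits. For Kupka–Smale diffeomorphisms we show that every saddle either has a transverse homoclinic point or is isolated in the chain recurrent set, and we prove a $C^r$ connecting lemma between two different saddles.

## 1. Introduction

A model for this article is the Poincaré–Bendixson theory. For a flow on the sphere, a closed orbit or a homoclinic loop meets a transverse segment at most once, so a push made along this segment acts on the orbit only once. For a diffeomorphism, an orbit may come back many times, and at all scales, near the place where one wants to push it. A $C^r$-small perturbation that moves a point by $\delta$ needs a support much larger than $\delta^{1/r}$, and so it also moves the intermediate returns.

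This is the obstacle in the following problem. Call *saddle* a hyperbolic periodic orbit $O$ that is neither a sink nor a source. An *almost homoclinic sequence* of $O$ is a sequence of orbit segments whose two endpoints tend to $O$ and which all leave some fixed neighborhood of $O$. Such a sequence exists, for instance, if $O$ is accumulated by other periodic orbits or is strictly contained in an $\omega$-limit set.

*If $O$ has an almost homoclinic sequence, can one create a homoclinic point of $O$ by a $C^r$-small perturbation?*

For $r=1$ the answer is yes on every closed manifold: this is Hayashi's connecting lemma [H]. For $r\ge2$ only special cases have been treated, to our knowledge. Mañé [M] reached $r=2$ for orbits that spend a positive proportion of their time arbitrarily near $O$. On the sphere, Robinson [R] and Pixton [P] treated every $r$ when the unstable manifold of $O$ itself accumulates on the stable manifold. Our goal is to answer the question on the sphere in general.

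We use results of Le Calvez and Tal [LT1] on transverse foliations and loops, and our argument resembles their forcing theory. In that theory an orbit is represented by a path transverse to a foliation. A transverse self-intersection of the path forces another orbit, which takes the shortcut [LT1, Proposition 23 and Corollary 24]. On the sphere, a recurrent path with no such intersection runs along a simple loop, and this loop meets every leaf at most once [LT1, Proposition 2]. So a complicated orbit forces one that behaves as in the Poincaré–Bendixson theory.

The forced orbit is only known to join two given leaves, which is not enough for a connecting problem. We take a shortcut on the stable and unstable branches of the saddle, and use the foliation to count the returns of the new orbit. The outcome (Proposition 3) is that a homoclinic orbit forces one that visits every free disk at most once. This bound is uniform under $C^0$ perturbations. We can thus create a homoclinic point by a perturbation that is only $C^0$-small, pass to the forced orbit, and then discard the perturbation. What remains is a pseudo-orbit of the original map with boundedly many returns near its jumps, and it can be closed in any topology.

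We now state the results. Throughout, $1\le r\le\infty$.

**Theorem A.** *Let $f$ be a $C^r$ diffeomorphism of $\mathbb S^2$ and $O$ a saddle with an almost homoclinic sequence. Then every $C^r$ neighborhood of $f$ contains a diffeomorphism that coincides with $f$ near $O$ and for which $O$ has a transverse homoclinic point.*

Bonatti and Crovisier [BC] extended the $C^1$ connecting lemma to pseudo-orbits, assuming that all periodic orbits are hyperbolic. We have the following $C^r$ counterpart for homoclinic points.

**Theorem B.** *Let $f$ be a $C^r$ diffeomorphism of $\mathbb S^2$ and $O$ a saddle of period $k$. Suppose that the fixed points of $f^{2k}$ are hyperbolic and that the chain recurrence class of $O$ is not reduced to $O$. Then the conclusion of Theorem A holds.*

In fact, most of the connection is already present before perturbing.

**Theorem C.** *Let $f$ be a $C^1$ diffeomorphism of $\mathbb S^2$ and $p$ a point of a saddle of period $k$. Suppose that $g=f^{2k}$ has finitely many fixed points and that an unstable branch $\Gamma$ of $p$ contains a chain recurrent point. Then there exist fixed points $p_0=p,p_1,\dots,p_m=p$ of $g$ and non fixed points $w_1\in\Gamma,w_2,\dots,w_m$ such that the $g$-orbit of $w_i$ converges to $p_{i-1}$ in the past and to $p_i$ in the future.*

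Recall that Kupka–Smale diffeomorphisms form a residual subset of $\mathrm{Diff}^r(\mathbb S^2)$.

**Corollary D.** *For a Kupka–Smale diffeomorphism of $\mathbb S^2$, every branch of a saddle that contains a chain recurrent point contains a transverse homoclinic point. A saddle with no homoclinic point is a chain recurrence class, and is isolated in the chain recurrent set.*

This was known for $C^1$-generic diffeomorphisms [BC]. For area preserving maps, where every point is chain recurrent, the $C^r$-generic existence of homoclinic points goes back to Pixton [P] on the sphere; see [O] and [LS] for other surfaces. For mildly dissipative maps of the disk with zero entropy, Crovisier, Pujals and Tresser [CPT] proved that a class containing a periodic point consists of periodic points. Le Calvez and Tal [LT2] obtain horseshoes from Birkhoff recurrence classes, but these horseshoes are not attached to a prescribed saddle.

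The weak Palis conjecture asserts that every diffeomorphism is approximated by a Morse–Smale one or by one with a transverse homoclinic point. It is known for $r=1$ [PS], [C]. On the sphere, the next statement reduces it, for every $r$, to the study of aperiodic classes.

**Corollary E.** *A Kupka–Smale diffeomorphism of $\mathbb S^2$ is Morse–Smale, or has a transverse homoclinic point, or has a chain recurrence class with no periodic point.*

Our last result concerns two saddles.

**Theorem F.** *Let $f$ be a $C^r$ Kupka–Smale diffeomorphism of $\mathbb S^2$ and $O$, $O'$ two distinct saddles.*

**i)** *If an $\omega$-limit set contains $O$ and $O'$, then these saddles are homoclinically related.*

**ii)** *Suppose that there are orbit segments whose first points tend to $O$ and whose last points tend to $O'$. Then every $C^r$ neighborhood of $f$ contains a diffeomorphism that coincides with $f$ near $O\cup O'$ and for which $W^u(O)$ meets $W^s(O')$ transversally.*

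Unlike in the $C^1$ theory, the orbits we construct need not pass near prescribed points, so we do not obtain a closing lemma. The genus also matters. Corollary D fails for the time one map of a Cherry flow on the torus [PM], and we do not know whether Theorem A holds there.

The article is organized as follows. Section 2 fixes the notations. In Section 3 we recall what we need about transverse foliations and prove the fundamental proposition. In Section 4 we use it to shorten pseudo-orbits. Theorems A, B, C and the two corollaries are proved in Section 5, and Theorem F in Section 6.

## 2. Notations

We endow $\mathbb S^2$ with its usual distance $d$. Let $g$ be a homeomorphism of $\mathbb S^2$, with fixed point set $\mathrm{fix}(g)$. A set is *free* if it is disjoint from its image. An *open disk* is a set homeomorphic to $\mathbb R^2$.

### 2.1. Chains

A *chain* is a sequence $(z_i)$ of points indexed by an interval of $\mathbb Z$. It is an *$\varepsilon$-chain* if $d(g(z_{i-1}),z_i)<\varepsilon$ for every $i$. Its *jumps* are the terms $z_i$ such that $z_i\neq g(z_{i-1})$. Its *number of visits* to a set $X$ is the number of indices $i$ such that $z_i\in X$.

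A point is *chain recurrent* if, for every $\varepsilon>0$, a non trivial $\varepsilon$-chain joins it to itself. Two such points are in the same *class* if, for every $\varepsilon>0$, each is joined to the other by an $\varepsilon$-chain. This relation is closed, the classes are compact and invariant, and all positive powers of $g$ have the same chain recurrent points.

### 2.2. Saddles and branches

Write $Q_t=[-t,t]^2$. A fixed point $p$ is a *topological saddle* if there is a continuous chart centered at $p$, whose image contains $Q_8$, in which
$$g(x,y)=(\pm2x,\pm y/2)\quad\text{on }Q_4 .$$
After rescaling, the domain of the chart can be taken arbitrarily small. We identify the squares $Q_t$ with subsets of the sphere.

The saddle is *positive* if both signs are $+$, in which case $g$ preserves the orientation. A positive saddle has two *unstable branches*, each one the union of the forward iterates of an open half of the $x$-axis of $Q_4$. The two *stable branches* are defined similarly. If $z$ belongs to a branch $\Gamma$, we write $\Gamma[p,z]$ for the arc of $\Gamma\cup\{p\}$ between $p$ and $z$.

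Let $O$ be a saddle of period $k$ of a diffeomorphism $f$. By the Hartman–Grobman theorem, the points of $O$ are positive saddles of $f^{2k}$. A *homoclinic point* of $O$ is a point of $W^u(O)\cap W^s(O)\setminus O$. The map $f$ is *Kupka–Smale* if its periodic orbits are hyperbolic and their stable and unstable manifolds meet only transversally. Two saddles are *homoclinically related* if the unstable manifold of each meets the stable manifold of the other transversally. We refer to [PM] for these notions and for the inclination lemma.

A non periodic point of $W^u(O)\cap W^s(O')$ is isolated in its orbit. So the intersection can be made transverse by composing $f$ with a small local rotation about this point. In the perturbation statements it will therefore be enough to produce an intersection.

## 3. Maximal isotopies, transverse foliations, primary points

### 3.1. Transverse loops

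Let $h$ be an orientation preserving homeomorphism of $\mathbb S^2$ and $I=(h_t)_{t\in[0,1]}$ an isotopy from the identity to $h$. The *trajectory* $I(z)$ is the path $t\mapsto h_t(z)$, and $I^n(z)$ is the concatenation of $I(z),\dots,I(h^{n-1}(z))$. Write $\mathrm{fix}(I)$ for the set of points fixed by every $h_t$ and $\mathrm{dom}(I)$ for its complement. The isotopy is *maximal* if no fixed point of $h$ in $\mathrm{dom}(I)$ has a trajectory contractible in $\mathrm{dom}(I)$. We use three known results.

**(a)** (Béguin–Crovisier–Le Roux [BCL].) For every isotopy $I_0$ from the identity to $h$, there is a maximal one $I$ such that $\mathrm{fix}(I_0)\subset\mathrm{fix}(I)$.

**(b)** (Le Calvez [L].) If $I$ is maximal, there is an oriented topological foliation $\mathcal F$ of $\mathrm{dom}(I)$ such that the trajectory of every point of $\mathrm{dom}(I)$ is homotopic in $\mathrm{dom}(I)$, with fixed endpoints, to a path positively transverse to $\mathcal F$.

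**(c)** (Le Calvez–Tal [LT1, Proposition 59].) Given a finite subset of a free open disk, one can choose $\mathcal F$ in (b) so that this subset is contained in one leaf.

A loop $\gamma$ has a *dual function* $\delta$ on its complement, defined up to a constant: $\delta(s')-\delta(s)$ is the algebraic intersection number of $\gamma$ with a path from $s$ to $s'$. We call $|\delta(s')-\delta(s)|$ the *degree* of $\gamma$ in the annulus $\mathbb S^2\setminus\{s,s'\}$. It is the absolute value of the homology class of $\gamma$ in this annulus. A simple loop has degree $0$ or $1$.

**Lemma 1.** *Let $I$ be a maximal isotopy of $h$ and $z$ a periodic point of period $n$. Suppose that a free open disk contains two distinct points of the orbit of $z$. Then there exist $s,s'\in\mathrm{fix}(I)$ such that the loop $I^n(z)$ has degree at least $2$ in $\mathbb S^2\setminus\{s,s'\}$. Each of $s$, $s'$ can be replaced by any point of its connected component in $\mathrm{fix}(I)$.*

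*Proof.* By (c), choose $\mathcal F$ so that the two points lie on a leaf $\phi$. Concatenating the paths given by (b), we get a transverse loop $\gamma$ that is homotopic to $I^n(z)$ in $\mathrm{dom}(I)$ and meets $\phi$ at least twice. Let $\delta$ be its dual function.

As explained in [LT1, §3.1], $\delta$ is monotone along $\phi$ and $\gamma$ is disjoint from the limit sets $\alpha(\phi)$ and $\omega(\phi)$. The values of $\delta$ on these two connected sets differ by the number of intersections of $\gamma$ with $\phi$, hence by at least $2$.

If $\alpha(\phi)$ meets $\mathrm{fix}(I)$, choose $s$ in the intersection. Otherwise $\alpha(\phi)$ is a closed leaf, by the Poincaré–Bendixson theorem. It bounds a closed disk disjoint from $\gamma$. This disk contains a point $s\in\mathrm{fix}(I)$, and $\delta$ is constant on it. In both cases $\delta(s)$ is the value of $\delta$ on $\alpha(\phi)$. Choose $s'$ in the same way from $\omega(\phi)$.

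The last assertion holds because $\delta$ is locally constant on $\mathrm{fix}(I)$. $\square$

### 3.2. Primary points

Let $p$ be a positive saddle of $h$, with an unstable branch $\Gamma$ and a stable branch $S$. As is customary, a point $z\in\Gamma\cap S$ is called *primary* if $\Gamma[p,z]\cup S[p,z]$ is a simple loop. The following shortcut is classical; Jordan curves of this kind are also the basis of [R] and [P].

**Lemma 2.** *If $\Gamma\cap S$ is not empty, it contains a primary point.*

*Proof.* Take $z_0\in\Gamma\cap S$. Near $p$, the compact arc $S[p,z_0]$ coincides with half of the $y$-axis, so it misses an initial part of $\Gamma$. Hence there is a first point of $\Gamma$ that belongs to $S[p,z_0]$. This point is primary. $\square$

### 3.3. The fundamental proposition

**Proposition 3.** *Let $p$ be a positive saddle of a homeomorphism $h$ of $\mathbb S^2$. If an unstable branch $\Gamma$ meets a stable branch $S$, then $\Gamma\cap S$ contains a point whose orbit visits every free open disk at most once. More precisely, every primary point has this property.*

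*Proof.* Let $z$ be primary. The simple loop $\ell=\Gamma[p,z]\cup S[p,z]$ contains the whole orbit of $z$. Suppose that a free open disk $D$ contains two points of this orbit. Shrinking $D$, we can suppose that $p\notin\overline D$.

Choose the chart at $p$ so that $\Gamma$ and $S$ start along the positive half-axes. Take its domain so small that it is disjoint from $D\cup h(D)\cup\{z\}$ and that $\ell$ meets $Q_4$ only along these half-axes. We modify $h$ twice inside the chart.

*First modification: an arc of fixed points.* Let $\alpha$ be the segment from $p$ to $(-1,-1)$. Then $h^{-1}(\alpha)$ is the segment from $p$ to $(-1/2,-2)$. Choose a homeomorphism $\kappa$ supported in $[-3,0]^2$ that coincides with $h^{-1}$ on $\alpha$. The map $h_1=h\circ\kappa$ fixes every point of $\alpha$, and it coincides with $h$ on $\ell\cup[0,4]^2$.

*Second modification: a periodic orbit.* Choose points
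$$u=h^{-i}(z)=(x,0),\qquad v=h^{j}(z)=(0,y),\qquad i,j>0,\quad 0<x,y\le 1.$$
Let $E$ be the union of the two round disks of radius $\rho<\min(x,y)/4$ centered at $u$ and $v$. For $\rho$ small, $E$ is free for $h_1$ and contains no other point of the orbit of $z$. Choose $n$ with $2^{-n}<\rho$ and set
$$v'=(2^{-n}x,y),\qquad u'=h^n(v')=(x,2^{-n}y).$$
The points $h^l(v')$, $0<l<n$, lie in $[0,1]^2\setminus E$.

Let $\psi$ be a homeomorphism supported in $E$ that sends $v$ to $v'$ and $u'$ to $u$, and set $h_2=\psi\circ h_1$. Then
$$u,\ h(u),\dots,\ h^{-1}(v),\ v',\ h(v'),\dots,\ h^{n-1}(v')$$
is a periodic orbit of $h_2$, of period $N=i+j+n$. It has two points in $D$, and $D$ is free for $h_2$. Since $E$ is free for $h_1$, the maps $h_1$ and $h_2$ have the same fixed points.

*The degree is at least two.* The map $h_2$ preserves the orientation and fixes $\alpha$ pointwise. Cutting the sphere along $\alpha$ and using Alexander's trick, we get an isotopy from the identity to $h_2$ that fixes $\alpha$. By (a), there is a maximal isotopy $I$ of $h_2$ with $\alpha\subset\mathrm{fix}(I)$.

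Lemma 1 gives $s,s'\in\mathrm{fix}(I)$ such that $I^N(u)$ has degree at least $2$ in $A=\mathbb S^2\setminus\{s,s'\}$. If one of these points is $p$, we replace it by the other end of $\alpha$. So $p\in A$. The set $\ell\cup[0,1]^2\cup E$ contains no fixed point of $h_1$ other than $p$, and is therefore included in $A$.

*The degree is at most one.* Let $\widetilde A$ be the universal covering space of $A$ and $T$ a generator of its automorphism group. Lifting $I$, we get a lift $\widetilde h_2$ of $h_2|_A$ that fixes every lift of $p$. Let $\widetilde\psi$ be the lift of $\psi$ supported in the preimage of $E$. Then $\widetilde h_1=\widetilde\psi^{-1}\circ\widetilde h_2$ is a lift of $h_1|_A$ that fixes every lift of $p$.

Lift $\ell$, described along $\Gamma$ and then along $S$, to a path $\widetilde\ell$ from a point $\widetilde p$ to a point $T^e(\widetilde p)$. Since $\ell$ is simple, $|e|\le1$. Write $\widetilde u$ and $\widetilde v$ for the lifts of $u$ and $v$ on $\widetilde\ell$.

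The map $h_1$ sends $\Gamma[p,h^{l}(z)]$ onto $\Gamma[p,h^{l+1}(z)]$ for $l<0$, and $S[p,h^l(z)]$ onto $S[p,h^{l+1}(z)]$ for $l\geq0$. As $\widetilde h_1$ fixes both ends of $\widetilde\ell$, the $\widetilde h_1$-orbit of $\widetilde u$ stays on $\widetilde\ell$. Hence $\widetilde h_1^{\,i+j}(\widetilde u)=\widetilde v$.

The set $[0,1]^2\cup E$ is simply connected, and its lift containing $T^e(\widetilde p)$ contains $\widetilde v$ and $T^e(\widetilde u)$. This lift is preserved by $\widetilde\psi$. For $0\le l<n$, the map $h_1$ sends the segment from $p$ to $h^l(v')$ onto the segment from $p$ to $h^{l+1}(v')$, and both segments lie in $[0,1]^2$. So the last $n$ steps of the lifted periodic orbit remain in this lift.

We conclude that $\widetilde h_2^{\,N}(\widetilde u)=T^e(\widetilde u)$. The degree of $I^N(u)$ is thus $|e|\le1$, a contradiction. $\square$

## 4. Shortening of homoclinic chains

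### 4.1. Realizability of chains

The next lemma is a version, with control of the support, of a classical fact (see Nitecki–Shub [NS]).

**Lemma 4.** *Let $g$ be a homeomorphism of $\mathbb S^2$, $Z$ a compact set, $U$ an open neighborhood of $Z$ with $\overline U\ne\mathbb S^2$, and $\eta>0$. There exists $\varepsilon>0$ with the following property. Every finite $\varepsilon$-chain with pairwise distinct terms and with jumps in $Z$ is an orbit segment of $\psi\circ g$, for some homeomorphism $\psi$ that is supported in $U$ and moves points by less than $\eta$.*

*Proof.* By a stereographic projection, regard $U$ as a bounded subset of $\mathbb R^2$. Fix a Lipschitz function $\chi:\mathbb R^2\to[0,1]$, supported in $U$ and equal to $1$ near $Z$.

Write $g(z_{i-1})=(x_i,y_i)$ and $z_i=(x'_i,y'_i)$, ignoring the possible index where both points are at infinity. After a rotation of the coordinates, the $x_i$ are pairwise distinct and so are the $y'_i$. Choose continuous functions $a,b:\mathbb R\to\mathbb R$, of size $O(\varepsilon)$, such that $a(x_i)=y'_i-y_i$ and $b(y'_i)=x'_i-x_i$. Set
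$$\psi_1(x,y)=\big(x,\ y+a(x)\chi(x,y)\big),\qquad \psi_2(x,y)=\big(x+b(y)\chi(x,y),\ y\big).$$
For $\varepsilon$ small, $\psi_1$ is increasing on every vertical line and $\psi_2$ on every horizontal line, so both are homeomorphisms. Set $\psi=\psi_2\circ\psi_1$.

If $z_i$ is not a jump, both maps fix it. If it is a jump, then $\chi=1$ at $(x_i,y_i)$ and at $(x_i,y'_i)$. In both cases $\psi(g(z_{i-1}))=z_i$. $\square$

### 4.2. Chains with boundedly many returns

Let $p$ be a positive saddle of $g$ and $\Gamma$ an unstable branch. A *homoclinic chain issued from $\Gamma$* is a chain indexed by $\mathbb Z$, with finitely many jumps, whose terms lie in $\Gamma$ near $-\infty$ and in a stable branch of $p$ near $+\infty$.

**Proposition 5.** *Let $Z$ be a compact set and $U$ an open neighborhood of $Z$ with $p\notin\overline U$. Suppose that for every $\varepsilon>0$ there is a homoclinic $\varepsilon$-chain issued from $\Gamma$ with jumps in $Z$. Then there is a sequence of homoclinic $1/n$-chains issued from $\Gamma$, with jumps in $U$, such that for every compact set $K$ disjoint from $\mathrm{fix}(g)$ the number of visits to $K$ is bounded independently of $n$.*

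*Proof.* Choose the chart at $p$ so small that $Q_8$ is disjoint from $U$. Let $\varepsilon$ be given by Lemma 4 for $\eta=1/n$, and take a homoclinic $\varepsilon$-chain as in the statement. Keep a finite part of it that begins on the half-axis of $\Gamma$ in $Q_1$ and ends on a stable half-axis in $Q_1$. Whenever two terms are equal, erase the loop between them; this creates no new jump.

By Lemma 4, the resulting chain is an orbit segment of a homeomorphism $h_n=\psi_n\circ g$. This map coincides with $g$ on $Q_4$. So $p$ is a positive saddle of $h_n$, and the unstable branch of $h_n$ that starts like $\Gamma$ meets a stable branch.

By Proposition 3, the intersection contains an orbit of $h_n$ that visits every $h_n$-free open disk at most once. For $g$, this orbit is a homoclinic $1/n$-chain issued from $\Gamma$, with jumps in $U$.

Cover $K$ by finitely many open disks whose closures are free for $g$. For $n$ large these disks are free for $h_n$, so the number of visits to $K$ is at most the number of disks. Each of the finitely many remaining chains visits $K$ finitely often. $\square$

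### 4.3. Two auxiliary results

The first one is the shadowing property of a saddle.

**Lemma 6.** *Fix a chart at a topological saddle $q$ of $g$, and $\eta>0$. If $\varepsilon$ is small, every $\varepsilon$-chain indexed by $\mathbb Z$ and not contained in $Q_1$ can be changed into an $\eta$-chain, by moving only its terms in $Q_1$ and by less than $\eta$, in such a way that:*

**i)** *there is no jump in $Q_{1/4}$, and the new jumps lie in $Q_3$;*

**ii)** *an infinite initial run in $Q_1$ becomes a half-orbit on the $x$-axis, and an infinite final run becomes a half-orbit on the $y$-axis, neither of them reduced to $q$;*

**iii)** *a run that is already a piece of orbit is unchanged.*

*Proof.* Write $g(x,y)=(\mu x,\lambda y)$ with $|\mu|=2$ and $|\lambda|=1/2$. In the chart, the errors of the chain are bounded by a number $\varepsilon'$ that tends to $0$ with $\varepsilon$.

Let $(x_l,y_l)_{i\le l\le j}$ be a maximal run in $Q_1$. Replace it by
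$$(\mu^{l-j}x_j,\ \lambda^{l-i}y_i)_{i\le l\le j},$$
where the first coordinate is $0$ if $j=+\infty$ and the second is $0$ if $i=-\infty$. This is a piece of orbit. Summing a geometric series shows that each coordinate has moved by at most $2\varepsilon'$.

By maximality of the run, $|y_i|\ge1/3$ if $i$ is finite and $|x_j|\ge1/3$ if $j$ is finite. New jumps can occur only at the indices $i$ and $j+1$, and the corresponding terms lie in $Q_3\setminus Q_{1/4}$. $\square$

The second one says that boundedly many returns are harmless in every topology.

**Lemma 7.** *Let $f$ be a $C^r$ diffeomorphism, $K$ a compact set and $K'$ a compact neighborhood of $K$. Consider $\varepsilon_n$-chains, with $\varepsilon_n\to0$, whose jumps lie in $K$ and whose number of visits to $K'$ is bounded. Suppose that their first term, if there is one, is not in $K'$.*

*Then, along a subsequence, there are smooth diffeomorphisms $\psi_n$ supported in $K'$ and converging to the identity in the $C^\infty$ topology, such that each chain becomes a piece of orbit of $\psi_n\circ f$ after deleting finitely many terms, none of them the first or the last.*

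*Proof.* Passing to a subsequence, suppose that the number of visits to $K'$ is constant and that the $l$-th visiting point converges to a point $a_l$. The jumps converge to points of $K$.

Suppose that $a_l=a_{l'}\in K$ with $l<l'$, and let $i<i'$ be the corresponding indices. Delete $z_i,\dots,z_{i'-1}$. The errors still tend to $0$, the jumps still converge to points of $K$, and the number of visits decreases. After finitely many such steps, every $a_l$ that belongs to $K$ is different from all the other limits.

Around these points choose disjoint closed balls, contained in $K'$ and containing no other $a_l$. For $n$ large, each ball contains exactly one term $z_i$, and all jumps are among these terms. Both $f(z_{i-1})$ and $z_i$ converge to the center of the ball. In a chart on each ball, let $\psi_n$ be the translation sending $f(z_{i-1})$ to $z_i$, cut off by a fixed bump function equal to $1$ near the center. $\square$

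## 5. Applications to homoclinic points

### 5.1. The connecting lemma

The following statement contains Theorems A and B.

**Theorem 8.** *Let $f$ be a $C^r$ diffeomorphism of $\mathbb S^2$, $O$ a saddle of period $k$, and $P$ the set of non hyperbolic fixed points of $f^{2k}$. Suppose that there are neighborhoods $V$ of $O$ and $N$ of $P$ such that, for every $\varepsilon>0$, some $\varepsilon$-chain from $O$ to $O$ leaves $V$ and has no jump in $N$. Then every $C^r$ neighborhood of $f$ contains a diffeomorphism that coincides with $f$ near $O$ and for which $O$ has a transverse homoclinic point.*

For Theorem A, attach both ends of the segments to $O$. The only jumps are then close to $O$, hence far from the compact set $P$. For Theorem B, the set $P$ is empty.

*Proof.* Set $g=f^{2k}$ and fix $p\in O$. Extend each given chain along $O$ so that it begins and ends at $p$. Run through it $2k$ times, keep one term out of $2k$, and extend it on both sides by the constant sequence $p$. We obtain chains of $g$ with arbitrarily small errors.

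The sets $O$ and $P$ are compact and invariant by $f$. So, for small errors, these chains leave a fixed neighborhood of $p$ and have no jump in a fixed open neighborhood $N'$ of $P$, which we take away from $p$.

The fixed points of $g$ outside $N'$ are hyperbolic, and so there are finitely many. Since the chains go from $p$ to $p$, for small errors they avoid fixed neighborhoods of those that are sinks or sources. At the others choose disjoint charts, each containing a single fixed point. Take the chart at $p$ so small that the chains leave it.

Apply Lemma 6 in each chart. We get homoclinic chains with arbitrarily small errors, whose jumps lie in a fixed compact set $Z$ disjoint from $\mathrm{fix}(g)$. We can suppose that they are all issued from the same branch.

Choose an open neighborhood $U$ of $Z$ and a compact neighborhood $K'$ of $K=\overline U$ that is disjoint from $\mathrm{fix}(g)$. Take the chains given by Proposition 5. Turn them into chains of $f$ by inserting $f(z_i),\dots,f^{2k-1}(z_i)$ after each term $z_i$.

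The jumps of these chains lie in $K$. Their number of visits to $K'$ is bounded, because the compact sets $f^{-j}(K')$, $0\le j<2k$, are disjoint from $\mathrm{fix}(g)$. Lemma 7 gives diffeomorphisms $\psi_n\circ f$ that converge to $f$ in the $C^r$ topology and coincide with $f$ near $O$. Only finitely many terms were deleted, so the resulting orbits are homoclinic to $O$. We make them transverse as in §2.2. $\square$

### 5.2. Existence of heteroclinic cycles

Theorem C is a particular case of the following result, which needs no differentiability.

**Theorem 9.** *Let $g$ be a homeomorphism of $\mathbb S^2$ with finitely many fixed points and $p$ a positive saddle. If an unstable branch $\Gamma$ of $p$ contains a chain recurrent point, then the conclusion of Theorem C holds.*

*Proof.* Let $a\in\Gamma$ be chain recurrent. Its class contains $p$, so there are $\varepsilon$-chains from $a$ to $p$ for every $\varepsilon>0$. Precede them by the backward orbit of $a$ and follow them by the constant sequence $p$.

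Choose the chart at $p$ so that $a\notin Q_1$. Lemma 6 turns these chains into homoclinic chains issued from $\Gamma$, with no jump in $Q_{1/4}$. Apply Proposition 5 with $U=\mathbb S^2\setminus Q_{1/8}$. For $n$ large, the chains obtained follow the half-axis of $\Gamma$ exactly, as long as they have not left $Q_{1/16}$.

Choose open neighborhoods $V_q$ of the fixed points, with $V_p\subset Q_{1/64}$, such that $\overline{V_q}\cup g(\overline{V_q})$ is disjoint from $\overline{V_{q'}}$ whenever $q\ne q'$. The number of terms outside $\bigcup V_q$ is bounded. Passing to a subsequence, we can suppose that:

- this number is constant;
- each of these terms converges;
- the difference between two consecutive such indices is constant or tends to infinity.

The differences that tend to infinity divide these terms into groups. The limits in each group lie on one orbit of $g$. Write $w_i$ for the first limit in the $i$-th group. It is not fixed, and $w_1\in\Gamma$.

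Between the $i$-th group and the next one, the chain stays in a single $V_{p_i}$, and we can suppose that $p_i$ does not depend on $n$. Before the first group and after the last one, it stays in $V_p$. So the orbit of $w_i$ eventually stays in $\overline{V_{p_{i-1}}}$ in the past and in $\overline{V_{p_i}}$ in the future.

By the bound of Proposition 5, this orbit visits every compact set disjoint from $\mathrm{fix}(g)$ finitely often. Hence it converges to $p_{i-1}$ in the past and to $p_i$ in the future. $\square$

### 5.3. Kupka–Smale diffeomorphisms

*Proof of Corollary D.* Replacing $f$ by $f^{-1}$ if necessary, consider an unstable branch $\Gamma$ of a point $p$ that contains a chain recurrent point. The fixed points of $g=f^{2k}$ are hyperbolic, so there are finitely many and Theorem C applies.

Each $p_i$ is both the past limit and the future limit of non fixed orbits, so it is neither a sink nor a source. The manifolds $W^u(p_{i-1})$ and $W^s(p_i)$ meet transversally at $w_i$. By the inclination lemma, $\Gamma$ meets each $W^s(p_i)$ transversally, and in particular $W^s(p)$.

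Now let $O$ be a saddle whose class is larger than $O$. Consider chains from $O$ to $O$ through another point of the class, with errors tending to $0$. Their first exit points from a small neighborhood of $O$ accumulate on a chain recurrent point of $W^u(O)\setminus O$. So $O$ has a homoclinic point.

Finally, suppose that chain recurrent points $x_n\notin O$ converge to $O$. Since $O$ is hyperbolic, the orbit of each $x_n$ has a point $y_n$ outside a fixed neighborhood of $O$. A limit of the $y_n$ belongs to the class of $O$, and we are in the previous situation. $\square$

*Proof of Corollary E.* Suppose that there is no transverse homoclinic point and that every class contains a periodic orbit. Sinks and sources are isolated classes, and so are saddles by Corollary D. The chain recurrent set is then compact and made of isolated periodic orbits, so it is finite. A Kupka–Smale diffeomorphism with this property is Morse–Smale. $\square$

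## 6. Applications to heteroclinic points

In this section $f$ is Kupka–Smale and $O$, $O'$ are distinct saddles. Fix $m$ such that all their points are positive saddles of $g=f^m$.

Choose open neighborhoods $W$ of $O$ and $W'$ of $O'$ such that $\overline W\cup f(\overline W)$ is disjoint from $\overline{W'}$. Take them so small that a half-orbit contained in $\overline W$ converges to $O$, and similarly for $\overline{W'}$. Choose a compact neighborhood $W_0$ of $O$ with $W_0\cup f(W_0)\subset W$, and define $W'_0$ in the same way.

The axes of a chart cut $Q_1$ into four closed *quadrants*. A quadrant is *recurrent* if both branches that bound it contain chain recurrent points. Its intersection with $Q_t$ is then a *recurrent corner of size $t$*.

### 6.1. Recurrent corners

Let $V\subset W_0$ be a neighborhood of $O$. An orbit segment of $f$ has *three passages* through $V$ if it is in $V$ at three times and leaves $W_0$ between any two of them. The point at the second time is called a *middle point*. The same definitions apply to $O'$.

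**Lemma 10.** *For every $t>0$ there is a neighborhood $V$ of $O$ such that every middle point belongs to a recurrent corner of size $t$.*

*Proof.* Otherwise there are neighborhoods $V_n$ shrinking to $O$ and middle points $w_n$ that converge to some $p\in O$ within a fixed non recurrent quadrant. Choose $\delta>0$ such that $f^j(Q_{2\delta})\subset W_0$ for $|j|\le m$.

The forward orbit of $w_n$ leaves $W_0$. Before it does, there is a first $g$-iterate $a_n$ whose first coordinate exceeds $\delta$ in modulus. A subsequence of $(a_n)$ converges to a point $a$ of the unstable branch that bounds the quadrant. The forward orbit of $a_n$ reaches $V_n$, so $a$ is chain recurrent.

The same argument in backward time applies to the stable branch. So the quadrant is recurrent, a contradiction. $\square$

The next lemma uses rectangles bounded by stable and unstable arcs, a standard device on surfaces (see for instance [BCS]).

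**Lemma 11.** *There exist $t>0$ and a $C^1$ neighborhood $\mathcal U$ of $f$ with the following property. Let $f'\in\mathcal U$ coincide with $f$ on $W_0\cup W'_0$. Suppose that an orbit segment of $f'$*

- *begins in $W^u(O,f')$ or in a recurrent corner of size $t$ at $O$, and*
- *ends in $W^s(O',f')$ or in a recurrent corner of size $t$ at $O'$.*

*Then $W^u(O,f')$ meets $W^s(O',f')$.*

*Proof.* Consider a recurrent quadrant at a point $p$. By the proof of Corollary D, its unstable branch is crossed transversally by $W^s(p)$ and its stable branch by $W^u(p)$. By the inclination lemma, the quadrant contains arbitrarily small rectangles with $p$ as a vertex, two sides in $W^s(p)$ and two sides in $W^u(p)$.

Choose such a small rectangle in each recurrent quadrant at $O$. The forward orbit of their stable sides, together with $O$, is a compact set $F\subset W^s(O)$. Then choose small rectangles disjoint from $F$ in the recurrent quadrants at $O'$.

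Take $t$ so small that each corner of size $t$ lies in its rectangle, away from the two sides that do not contain the periodic point. By transversality, the rectangles have continuations with all these properties for every $f'$ as in the statement, if $\mathcal U$ is small. We now work with $f'$ and a segment from $x$ to $y=f'^{\,n}(x)$.

If $x\in W^u(O)$ and $y\in W^s(O')$, there is nothing to prove.

Suppose that $x\in W^u(O)$ and that $y$ lies in a rectangle $R'$ at $O'$. An arc of $W^u(O)$ joins $O$ to $y$, so it meets $\partial R'$. It cannot meet $W^u(O')$, so it meets $W^s(O')$. The case where $x$ lies in a rectangle and $y\in W^s(O')$ is symmetric.

Suppose finally that $x\in R$ and $y\in R'$, where $R$ and $R'$ are rectangles at $O$ and $O'$. The connected set $R'$ meets $f'^{\,n}(R)$ and contains a point of $O'$, which is not in $f'^{\,n}(R)$. So $R'$ meets the curve $f'^{\,n}(\partial R)$. This curve contains a point of $O$, which is not in $R'$, so it meets $\partial R'$. The intersection point is not on the image of a stable side of $R$, by the choice of $R'$. It therefore lies in $W^u(O)$, and hence in $W^s(O')$. $\square$

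### 6.2. Proof of Theorem F

Take $t$ as in Lemma 11, then open neighborhoods $V$ of $O$ and $V'$ of $O'$ as in Lemma 10.

Let us prove **i)**. A forward orbit that accumulates on $O$ and $O'$ has middle points in $V$ and in $V'$ at arbitrarily large times. Lemma 11, applied to $f'=f$, shows that $W^u(O)$ meets $W^s(O')$. The roles of $O$ and $O'$ can be exchanged, and the intersections are transverse because $f$ is Kupka–Smale.

Let us prove **ii)**. We modify the beginning of the given segments, passing to subsequences when needed.

If they have three passages through $V$, delete the part before a middle point. They now begin in a recurrent corner.

Otherwise, let $a_n$ be their first point outside $W$. The time needed to reach it tends to infinity, so we can suppose that $a_n$ converges to a point $a\in W^u(O)\setminus(W\cup W')$. Choose $j$ with $f^{-j}(a)\in V$, and a closed ball $B$ around $a$, disjoint from $W_0$, such that $f^{-j}(B)\subset V$. Three visits to $B$ from $a_n$ onward, at times more than $j$ apart, would give three passages through $V$. So the number of these visits is bounded. Replace the part before $a_n$ by the strict backward orbit of $a$. This creates at most one jump, at $a_n$, and its size tends to $0$.

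Now treat the end of the remaining orbit segments symmetrically. Either we cut them at a middle point in $V'$, or we make them jump to a point $b\in W^s(O')\setminus(W\cup W')$ and continue along its forward orbit. In the second case they visit a ball around $b$ boundedly often.

The added half-orbits converge to $O$ and $O'$, so they add boundedly many visits to these balls. Shrink the balls so that they are disjoint from $W_0\cup W'_0$ and from its image by $f$.

By Lemma 7, there are diffeomorphisms converging to $f$ in the $C^r$ topology, equal to $f$ on $W_0\cup W'_0$, that have an orbit segment as in Lemma 11. For these maps $W^u(O)$ meets $W^s(O')$, and we make the intersection transverse as in §2.2. $\square$
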